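\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\setlist[enumerate]{label=\textnormal{(\roman*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb C}
\newcommand{\pp}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\EE}{\mathbf E}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title{On Enumerating the Zeros of Polynomial Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the problem of listing all complex zeros of $n$ homogeneous
polynomials in $n+1$ variables. We prove that, after a randomized polynomial
time preprocessing, the zeros can be numbered so that the zero with any given
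number is computable in polynomial time. This holds for every system, up to
an exponentially small backward error. For systems with simple zeros no
backward error is needed, and the cost is polynomial in the logarithm of the
condition number. In particular, the zeros can be listed with polynomial delay,
in polynomial space, and in total time linear in the B\'ezout number.

The proof uses a homotopy along a pseudorandom Brownian bridge. A bounded
subharmonic function shows that all of its exponentially many solution paths
are easy to follow at once.
\end{abstract}

\maketitle

\section{Introduction}

\emph{B\'ezout's theorem} says that a general system $f=(f_1,\ldots,f_n)$ of
forms of degrees $d_1,\ldots,d_n$ has $\cD=d_1\cdots d_n$ zeros in the complex
projective space $\pp^n$. One proof deforms the system
$x_j^{d_j}-x_0^{d_j}=0$, $1\le j\le n$, into~$f$, and so matches tuples of roots
of unity with zeros of~$f$. \emph{Homotopy continuation} turns this proof into
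a standard numerical method. The number $\cD$ can be exponential in the size of
the input, as it is for quadrics.

The complexity theory of this method goes back to Shub and Smale
\cite{SS93,SS96}, see also \cite{BC13}. Smale's 17th problem \cite{Sma98} asks
for \emph{one} zero of a \emph{random} system in average polynomial time. It was
solved by Beltr\'an and Pardo \cite{BP09} with a randomized algorithm and,
following B\"urgisser and Cucker \cite{BC11}, by Lairez \cite{Lai17} with a
deterministic one. The algorithm of \cite{BP11} returns an equidistributed
zero, so that repeated runs collect all zeros. Its cost is again bounded on
average over the input.

For \emph{all} zeros of a \emph{given} system, the classical algorithms work
with objects of size at least~$\cD$ and take time superlinear in~$\cD$, see
\cite{Ren89,GLS01,HL21}. Continuation treats one zero at a time, but the usual
bounds on its cost are polynomial in the condition numbers along the path,
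and these can be exponentially large. Beltr\'an and Shub \cite{BS09} proved that
there exist paths whose cost is logarithmic in the condition number of the
endpoint. Such a path depends on the unknown zero. One can thus ask whether
every system admits a single, efficiently constructible homotopy for which
\emph{each} of the $\cD$ solution paths has polynomial cost. We show that it
does.

Throughout, $n\ge2$ and all $d_j\ge2$. The forms $f_j$ are given by
division-free arithmetic circuits whose inputs are the variables and the
constants $-1$ and $\ii=\sqrt{-1}$. The \emph{size} $s$ is an upper bound
on~$n$, on the $d_j$, on the size and the formal degree of the circuits (every
input has formal degree one), and on $\log_2(1/\eps)$ for the accuracy $\eps$
below. This includes dense and sparse polynomials over $\mathbb Z[\ii]$ with
degrees in unary. Time is counted in bit operations. We write $V(f)\subset\pp^n$
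for the set of zeros, and $[\cD]=\{1,\ldots,\cD\}$.

\begin{thm}[Main Theorem]\label{t:main}
There is a probabilistic algorithm which, given any $f$ and $\eps$, outputs in
time $\poly(s)$ a binary string, called the key, and a system $g$ of the same
degrees whose coefficients are within $\eps$ of those of~$f$. With probability
at least $1-2^{-s}$, all zeros of $g$ are simple and there is a bijection
\[
z:[\cD]\longrightarrow V(g)
\]
with the following properties.
\begin{enumerate}
\item For every $a\in[\cD]$ and $p\ge1$, a deterministic algorithm computes
$z(a)$ to within $2^{-p}$ from $a$ and the key, in time $\poly(s,p)$.
\item For every $a\in[\cD]$, a deterministic algorithm computes $a$ from the key
and $\poly(s)$ digits of $z(a)$, in time $\poly(s)$.
\end{enumerate}
\end{thm}

The point of the theorem is that one short key serves all $\cD$ zeros, with no
exceptions and no repetitions. Nothing is assumed about~$f$, which may have
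infinitely many zeros. When its zeros are simple, we can dispense with~$g$. Let
$\mu(f)$ be the largest norm of the pseudoinverse of the Jacobian matrix
$Df(x)$, over unit vectors $x$ with $f(x)=0$. Up to a factor $2^{\poly(s)}$,
this is the condition number of \cite{SS93}.

\begin{cor}\label{c:main}
Suppose that all zeros of $f$ are simple, and that $s\ge\log_2\mu(f)$. Then
Theorem~\ref{t:main} holds with $g=f$. In particular, with probability at least
$1-2^{-s}$, the zeros of $f$ can be listed to within $2^{-p}$, each exactly once,
with delay and space $\poly(s,p)$, and in total time $\cD\cdot\poly(s,p)$.
\end{cor}

We change one equation at a time, as in regeneration \cite{HSW11}, and take long
steps controlled by Taylor series, as in \cite{TVV20}. The homotopy parameter
follows a planar Brownian bridge. Our estimate for the number of steps is in the
spirit of the analysis of the walk on spheres by Binder and Braverman
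\cite{BB12}, who also use subharmonic functions. Here the walk lives on a curve
of exponential degree, and the new ingredient is a potential on that curve
whose oscillation is only polynomial. Generating the bridge on demand is an
idea from \cite{GL97}, see also \cite{GGN10}.

In Section~\ref{s:curves}, we reduce the theorem to lifting a path to a branched
cover of the plane. Section~\ref{s:walk} constructs the potential and proves a
tail bound for random walks on the cover. In Section~\ref{s:main}, we construct
the path and the lifting algorithm. We conclude with remarks in
Section~\ref{s:final}.

\section{Polynomial systems and branched covers}\label{s:curves}

\subsection{Conventions}
We may assume that $s$ exceeds a suitable absolute constant. A positive number
is \emph{moderate} if it lies between $2^{-s^c}$ and $2^{s^c}$, for an absolute
constant~$c$. We use \emph{moderately bounded} for one-sided estimates. For
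example, $\cD\le s^s$ is moderate. The $f_j$ and their derivatives are moderately
bounded on balls of moderate radius. The proof chooses a bounded number of
parameters in succession, each an explicit function of~$s$.

We use the following standard form of the inverse function theorem.

\begin{lemma}\label{l:ift}
Let $F:\cc^m\to\cc^m$ be holomorphic, with $\|D^2F\|\le M$ on the unit ball
around~$x$ and $\|DF(x)^{-1}\|\le\beta$, where $M,\beta\ge1$. On the ball of
radius $1/(2\beta M)$ around~$x$, the map $F$ is injective and its inverse is
holomorphic and $2\beta$-Lipschitz. The image contains the ball of radius
$1/(4\beta^2M)$ around $F(x)$.
\end{lemma}

Suppose that $x$ solves one of our square systems, with $\|x\|$, $\beta$ and $M$
moderately bounded. Given $\poly(s)$ digits of~$x$, Newton's method with rounding
gives $p$ digits in time $\poly(s,p)$. We then say that $x$ is \emph{known}.

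\begin{lemma}\label{l:row}
Let $A$ be a matrix with right inverse~$N$, let $\ell$ be a row vector, and let
$v$ be a column vector. Suppose that $\|N\|,\|\ell\|,\|v\|\le M$, where $M\ge1$,
and that $\|(Av,\ell v)-(0,1)\|\le 1/(4M^2)$. Then $\binom{A}{\ell}$ has a right
inverse of norm at most $8M^3$.
\end{lemma}

\begin{proof}
The product $\binom{A}{\ell}(N\mid v)$ is within $1/(4M^2)$ of
$\bigl(\begin{smallmatrix}I&0\\ \ell N&1\end{smallmatrix}\bigr)$, whose inverse
has norm at most $2M^2$. So the product has an inverse of norm at most $4M^2$.
\end{proof}

\subsection{A random perturbation}
Put $d_{n+k}=d_k$. Start from the $2n$ forms
\[
x_1^{d_1}-x_0^{d_1},\ \ldots,\ x_n^{d_n}-x_0^{d_n},\ f_1,\ \ldots,\ f_n.
\]
Let $F_\nu$ be the $\nu$-th of them plus
\[
\sum_i e_{\nu i}\,x_i^{d_\nu}
+\sum_{i\ne j}\bigl(e'_{\nu ij}\,x_i^{d_\nu-1}x_j
+e''_{\nu ij}\,x_i^{d_\nu-2}x_j^2\bigr).
\]
The real and imaginary parts of all the coefficients $e,e',e''$ are independent
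and uniform on $[0,\eps_0)\cap2^{-B}\mathbb Z$. Here $\eps_0$ is a sufficiently
small moderate power of two, and $B=\poly(s)$ is chosen below. We set
$g=(F_{n+1},\ldots,F_{2n})$. It is within $\eps$ of~$f$.

\begin{lemma}\label{l:thin}
Let $G_0,\ldots,G_m$ be complex functions of the random coefficients and of a
point $y$ in a polydisc of radius $W\ge1$ in $\cc^m$. Suppose that they are
$M$-Lipschitz in~$y$ for the maximum norm, where $M\ge1$. Suppose that there are
distinct random coefficients $e_0,\ldots,e_m$ such that $G_l-e_l$ does not depend
on $e_l,\ldots,e_m$, for every~$l$. Then, for $2^{-B}\le\eta\le1$ and an absolute
constant~$C$,
\[
\Pr\Bigl[\,\min_y\max_l|G_l|\le\eta\,\Bigr]\le(CMW/\eps_0)^{2m+2}\,\eta^2.
\]
\end{lemma}

\begin{proof}
Take an $(\eta/M)$-net with $O(MW/\eta)^{2m}$ points. On the event in question,
all $|G_l|\le2\eta$ at some point of the net. At a fixed point this has
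probability $O(\eta/\eps_0)^{2m+2}$, as we see by revealing the other
coefficients first and then $e_0,\ldots,e_m$ in order.
\end{proof}

By \emph{chart $i$} we mean the set of $x\in\cc^{n+1}$ with
$x_i=1=\|x\|_\infty$. Derivatives in a chart are taken in the other $n$
coordinates. For $k\in[n]$, let
\[
C_k=\{F_{k+1}=\cdots=F_{k+n-1}=0\}\subset\pp^n.
\]

\begin{lemma}\label{l:generic}
There are moderate $\eta_1,\eta_2$ such that, with probability at least
$1-2^{-s-1}$, the following hold at every point $x$ of every chart~$i$.
\begin{enumerate}
\item Among any $n+1$ consecutive forms, one has $|F_\nu(x)|>\eta_1$.
\item Let $H$ consist of $r$ consecutive forms, where $r\in\{n-1,n\}$. If
$\|H(x)\|_\infty\le\eta_1$, then $DH(x)$ has a moderately bounded right inverse.
\item If $x\in C_k$, then $C_k$ has a local parametrization $\chi(t)$ with
$\chi(0)=x$ and $\chi_i=1$, holomorphic and moderately bounded on a disc of
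moderate radius, with the following property. If $G$ is $F_k+\alpha F_{k+n}$ or
$\alpha F_k+F_{k+n}$ with $|\alpha|\le1$, then one of the coefficients of
$1,t,t^2$ in $G(\chi(t))$ has modulus greater than~$\eta_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply Lemma~\ref{l:thin} three times, and take a union bound over the
polynomially many discrete choices. For (i), take $y=x$, so that $m=n$. The
functions are the $F_\nu(x)$, paired with the coefficients $e_{\nu i}$.

For (ii), take $y=(x,\lambda)$, where $\lambda$ is a row vector of length~$r$
with $\lambda_{\nu_0}=1=\|\lambda\|_\infty$. Then $m=n+r-1$. The functions are
the $n$ entries of $\lambda\,DH(x)$, paired with the $e'_{\nu_0ij}$, followed by
the $r$ entries of $H(x)$, paired with the $e_{\nu i}$. Outside the bad event,
$\|H(x)\|_\infty\le\eta_1$ implies
$\|\lambda\,DH(x)\|_\infty\ge\eta_1\|\lambda\|_\infty$ for all~$\lambda$. This
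gives (ii). Fix $\eta_1$ so that these two bad events have total probability at
most $2^{-s-2}$.

By (ii) with $r=n-1$, at each $x\in C_k$ some maximal minor of $DH(x)$ has
moderate modulus. Lemma~\ref{l:ift} then gives a parametrization
$\chi(t)=x+tv+t^2w+\cdots$ with $\chi_j(t)=x_j+t$, for some $j\ne i$. Here
$\|v\|_\infty,\|w\|_\infty\le W$, where $W$ is moderate and determined
by~$\eta_1$.

For (iii), let $y=(x,v,w,\alpha)$ range over all tuples with
$v_i=w_i=w_j=0$, $v_j=1$, and the other entries bounded by~$W$. Then $m=3n-1$.
For each of the $n$ forms $F_{k+1},\ldots,F_{k+n-1},G$, take the coefficients of
$t^2,t,1$ in its value at $x+tv+t^2w$. Pair them, in this order, with
$e''_{\nu ij},e'_{\nu ij},e_{\nu i}$. For $G$, the index $\nu$ is that of the form
with multiplier one. These are $3n$ functions. On an actual parametrization of
$C_k$ the first $3n-3$ of them vanish, so (iii) holds outside the bad event.
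Choose $\eta_2$ to make its probability at most $2^{-s-2}$, and finally choose
$B$ with $2^{-B}\le\min(\eps_0,\eta_1,\eta_2)$.
\end{proof}

From now on we assume the conclusions of Lemma~\ref{l:generic}.

\subsection{Changing one equation}
Fix $k\in[n]$, and put $d=d_k$ and $T=2^s$. On $\cc^{n+1}$, define
\[
\Psi=(F_{k+1},\ldots,F_{k+n-1},\,F_k+F_{k+n}-1),\qquad \tau=F_k,\qquad
\Phi=(\Psi,\tau),\qquad J=\det D\Phi.
\]
Let $Z=\{\Psi=0\}$. We regard $\tau$ as a function on~$Z$. The $d$-th roots of
unity act freely on $Z$ by scaling and preserve~$\tau$. Their orbits on
$\tau^{-1}(0)$ are the projective zeros of $F_k,\ldots,F_{k+n-1}$. Their orbits
on $\tau^{-1}(1)$ are those of $F_{k+1},\ldots,F_{k+n}$.

\begin{prop}\label{p:cover}
The curve $Z$ is smooth, and $\tau:Z\to\cc$ is a finite branched cover with a
moderately bounded number $N$ of critical values. There are moderate $R\ge1$
and $\sigma,r_0\le1$ such that:
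\begin{enumerate}
\item If $\|\Phi(x)\|\le2T$, then $\|x\|\le R$.
\item If moreover $\|\Psi(x)\|\le\sigma$, then $D\Psi(x)$ has a right inverse of
norm at most $1/\sigma$.
\item At each ramification point over a value $b$ with $|b|\le T+2$, there is a
local parametrization $\chi$ of~$Z$, holomorphic for $|w|<r_0$, with
$\tau(\chi(w))=b+w^2$.
\item On the fibers over $0$ and~$1$, the norm of $D\Phi^{-1}$ is moderately
bounded. No critical value is within $r_0$ of $0$ or~$1$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{l:generic}(i) and homogeneity,
$\max_{k\le\nu\le k+n}|F_\nu(x)|\ge\eta_1\|x\|_\infty$ when $\|x\|_\infty\ge1$.
This gives (i), and shows that $\Phi$ is proper, hence finite.

In (ii) we may assume $|F_k(x)+F_{k+n}(x)|\ge1/2$, so $\|x\|$ is moderate. Rescale
$x$ into a chart and apply Lemma~\ref{l:generic}(ii). For small $\sigma$, the
first $n-1$ rows of $D\Psi(x)$ have a right inverse with a moderate bound that
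does not depend on~$\sigma$. By Euler's identity, $D\Psi(x)\,x/d$ is within
$s\sigma$ of $(0,\ldots,0,1)$. Lemma~\ref{l:row} gives (ii). The same argument
shows that $Z$ is smooth everywhere. The ramification points are the finitely
many solutions of $\Psi=J=0$, and B\'ezout's inequality bounds their number.

The first claim of (iv) follows in the same way from Lemma~\ref{l:generic}(ii)
with $r=n$. The second follows by applying Lemma~\ref{l:ift} at all points of the
two fibers.

For (iii), note that $Z$ is an unramified cover of the part of $C_k$ where
$F_k+F_{k+n}\ne0$, and that there
\[
\tau-b=\frac{(1-b)F_k-bF_{k+n}}{F_k+F_{k+n}}.
\]
Use the parameter $t$ of Lemma~\ref{l:generic}(iii) at the given point. The
denominator has moderate modulus on a disc of moderate radius, since $\|x\|$ is
moderate. The numerator is one of the forms $G$ times a factor of moderate
modulus, and it vanishes to order at least two. Thus $\tau-b=ct^2(1+E(t))$, where
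$|c|$ is moderate, $E(0)=0$, and $|E|\le1/2$ on a disc of moderate radius. Apply
Lemma~\ref{l:ift} to $w=t\sqrt{c(1+E(t))}$, and lift to $Z$ by taking a $d$-th
root of the denominator.
\end{proof}

\subsection{Reduction to path lifting}

\begin{lemma}[Main Lemma]\label{l:main}
A uniformly random string of length $\poly(s)$ determines a path from $0$ to $1$
in~$\cc$ such that the following holds with probability at least $1-2^{-2s}$.
Every point of $\tau^{-1}(0)\cup\tau^{-1}(1)$ is an end of a lift of this path
that avoids the ramification points. Given the string, if one end of such a lift
is known, then the other can be computed in deterministic time $\poly(s)$.
\end{lemma}

We prove this in $\S$\ref{ss:proof}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Put $V_k=V(F_k,\ldots,F_{k+n-1})$, so that $V_{n+1}=V(g)$. All these zeros are
simple by Lemma~\ref{l:generic}(ii). Since $\eps_0$ is small,
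Lemma~\ref{l:ift} gives a known point of $V_1$ near each
$(1:\omega_1:\cdots:\omega_n)$ with $\omega_j^{d_j}=1$. These $\cD$ points are
distinct, so they form all of~$V_1$. Mixed radix notation identifies them
with~$[\cD]$.

Apply the Main Lemma for each $k\in[n]$. Lifts that avoid the ramification points
are determined by either end. They therefore define a bijection
$\tau^{-1}(0)\to\tau^{-1}(1)$ which commutes with the $d_k$-th roots of unity. It
descends to a bijection $V_k\to V_{k+1}$. To evaluate it, rescale a point of
$V_k$ so that $F_{k+n}=1$, using any $d_k$-th root, and lift. By
Lemma~\ref{l:generic}(i), the scaling factor from a chart has moderate modulus.
The inverse is evaluated in the same way.

Let $z$ be the composition of these bijections. The key consists of the forms
$F_\nu$ and the $n$ strings. All stages obey the same bounds, and Newton's method
restores the precision between them. The probability of failure is at most
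$2^{-s-1}+n2^{-2s}\le2^{-s}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
Let $x$ be a unit vector with $f(x)=0$. By Lemma~\ref{l:row}, the square system
$f(y)=0$, $\langle y,x\rangle=1$ has a moderately bounded inverse Jacobian
at~$x$. By Lemma~\ref{l:ift}, the $\cD$ zeros of $f$ are moderately separated,
and each lies within $M\eps$ of a zero of~$g$, for a moderate $M$ and all
sufficiently small moderate~$\eps$. For such $\eps$ this is a bijection
$V(f)\to V(g)$, which Newton's method evaluates in both directions. Apply
Theorem~\ref{t:main} with this~$\eps$, replacing $s$ by a suitable $\poly(s)$.
\end{proof}

\section{Random walks on the cover}\label{s:walk}

\subsection{The radius of a sheet}
Let $x\in Z$ be unramified, with $|\tau(x)|\le T+1$. Let $\phi_x$ be the local
inverse of $\tau$ through~$x$. Define $\rho(x)$ as the largest $r\le1$ such that
$\phi_x$ is holomorphic on the open disc of radius $r$ around $\tau(x)$. For
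$t$ in this disc,
\begin{equation}\label{eq:lip}
\rho(\phi_x(t))\ge\rho(x)-|t-\tau(x)|.
\end{equation}

As $\tau$ is a finite branched cover, $\phi_x$ has a limit at each boundary point
of the disc. If all these limits are unramified, then $\phi_x$ extends to a larger
disc. So if $\rho(x)<1$, there is a point $b=b(x)$ with $|b-\tau(x)|=\rho(x)$ at
which $\phi_x$ tends to a ramification point. A holomorphic section of $\tau$
cannot pass through a ramification point. Hence, for $t$ in the disc,
\begin{equation}\label{eq:upper}
\rho(\phi_x(t))\le|t-b|.
\end{equation}
This is the classical reason why $-\log\rho$ is subharmonic. The next lemma says
that its singularities are cancelled by those of $\log|J|^2$. Put
\[
\theta(x)=\log\bigl(|J(x)|^2/\rho(x)\bigr).
\]

\begin{lemma}\label{l:theta}
We have $|\theta|\le\poly(s)$. Moreover, there are moderate $r_1<1$ and $M_1$ with
the following property. Let $\rho(x)\le r\le r_1$ and $b=b(x)$. Let $x'$ be the
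end of the lift from $x$ of a path that avoids $b$ and stays within $r$ of
$\tau(x)$. Then
\[
\rho(x')=|\tau(x')-b|\qquad\text{and}\qquad
|\theta(x')-\theta(x)|\le M_1\sqrt r.
\]
\end{lemma}

\begin{proof}
Let $Y$ be the last column of the adjugate of $D\Phi$. Its entries are the signed
maximal minors of $D\Psi$, so $\|Y\|\ge\sigma^n$ on the part of $Z$ where
$|\tau|\le2T$, by Proposition~\ref{p:cover}(ii). Along any holomorphic arc $x(w)$
in~$Z$,
\begin{equation}\label{eq:cramer}
J\,\frac{dx}{dw}=\frac{d\tau}{dw}\,Y.
\end{equation}

Put $r_1=r_0^2/16$, and first let $\rho(x)\le r\le r_1$. Let $\chi$ be given by
Proposition~\ref{p:cover}(iii) at the limit of $\phi_x$ at~$b$. Then
$\phi_x(t)=\chi(\sqrt{t-b}\,)$ for a branch of the square root, first near $b$ and
then on the whole disc. The lifted path thus consists of points $\chi(w)$ with
$0<|w|^2\le2r$. At such a point the section $\chi(\sqrt{t-b}\,)$ is holomorphic on
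the disc of radius $|w|^2$, and tends to a ramification point at~$b$. Therefore
\[
\rho(\chi(w))=|w|^2,\qquad \theta(\chi(w))=\log|j(w)|^2,\qquad
\text{where } j(w)=J(\chi(w))/w.
\]
By Schwarz's lemma, $|j|$ is moderately bounded above for $|w|<r_0$. By
\eqref{eq:cramer} we have $j\chi'=2Y$. Cauchy's estimate for $\chi'$ then gives
$|j|\ge\sigma^nr_0/R$ for $|w|\le r_0/2$. On this disc, $\log|j|^2$ is therefore
bounded by $\poly(s)$ in modulus and has a moderate Lipschitz constant. This
proves all claims when $\rho(x)\le r_1$.

If $\rho(x)>r_1$, apply \eqref{eq:cramer} and Cauchy's estimate to~$\phi_x$. We get
$|J(x)|\ge\sigma^nr_1/R$. So $|J(x)|$ and $\rho(x)$ are both moderate.
\end{proof}

\subsection{A bounded potential}
For an integer $L$, put
\[
h=2^{-L},\qquad q=L\sqrt h,\qquad \Lambda=4\log(1+4/h)+4.
\]
Fix $L=\poly(s)$ so large that
\begin{equation}\label{eq:L}
L\ge s^2,\qquad 100\,q\le r_1,\qquad \Lambda M_1\sqrt q\le\frac1{10L^2}.
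\end{equation}
Since $s$ is large, we also have $1+2L\le T$.

A \emph{standard Gaussian} $\Gamma\in\cc$ has density $e^{-|z|^2}/\pi$. Let $\xi$
be distributed as $\sqrt h\,\Gamma$ conditioned on $|\Gamma|\le L$. Its law is
rotation invariant, $|\xi|\le q$, and $\EE|\xi|^2\ge h/2$. A \emph{step} from
$x\in Z$ goes to the end $x'$ of the lift of the segment
$[\tau(x),\tau(x)+\xi]$. We always start over a regular value, so that almost
surely no segment meets a critical value. Define the \emph{cost} and the
\emph{potential} by
\[
c(x)=\frac h{\max(\rho(x),q)^2},\qquad U(x)=\psi(\rho(x))+\Lambda\,\theta(x),
\]
where, for $z\in\cc$,
\[
\psi(z)=u(z)^2+2u(z),\qquad u(z)=\log(1+|z|^2/h).
\]
We have $c\le1$, and $|U|\le\poly(s)$ by Lemma~\ref{l:theta}.

\begin{lemma}\label{l:drift}
If $|\tau(x)|\le T$, then \ $\EE\,U(x')-U(x)\ge c(x)/10-h$.
\end{lemma}

\begin{proof}
We have $\Delta u=4h/(h+|z|^2)^2$ and $|\nabla u|^2=4|z|^2/(h+|z|^2)^2$. Hence
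$\Delta\psi\ge8/(h+|z|^2)$. The mean of $\psi$ on a circle of radius $r$ exceeds
its value at the center by at least $r^2/4$ times the minimum of $\Delta\psi$ on
the disc. Since $h\le q^2$, this gives
\begin{equation}\label{eq:gain}
\EE\,\psi(z+\xi)-\psi(z)\ \ge\ \frac h{h+(|z|+q)^2}\ \ge\ \frac h{5\max(|z|,q)^2}.
\end{equation}
Write $U=P(\rho)+2\Lambda\log|J|$, where $P(r)=\psi(r)-\Lambda\log r$. The
function $P$ is nonincreasing on $(0,2]$, because $r\psi'(r)\le4u(r)+4\le\Lambda$
there. Note also that $\log|J\circ\phi_x|$ is harmonic on the disc of radius
$\rho(x)$.

Suppose that $\rho(x)=1$. Then $P(\rho(x'))\ge P(1)$, so $\EE\,U(x')\ge U(x)$. This
suffices, as $c(x)=h$.

Suppose that $q<\rho(x)<1$, and put $z=\tau(x)-b(x)$. By \eqref{eq:upper},
\[
U(x')\ge\psi(z+\xi)-\Lambda\log|z+\xi|+2\Lambda\log|J(x')|,
\]
with equality at $\xi=0$. The last two terms are harmonic in $\xi$ for
$|\xi|<\rho(x)$. By \eqref{eq:gain}, the expected increase of $U$ is at least
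$c(x)/5$.

Finally, suppose that $\rho(x)\le q$, so that $c(x)=1/L^2$. Take the same $z$, and
apply Lemma~\ref{l:theta} with $r=q$. Then $\rho(x')=|z+\xi|$, and by \eqref{eq:L}
the term $\Lambda\theta$ changes by at most $c(x)/10$. Now \eqref{eq:gain} gives
the claim.
\end{proof}

\begin{prop}\label{p:tail}
Let $x_0,x_1,\ldots$ be the random walk with these steps, stopped when
$|\tau|>T$. Let $S$ be the sum of $c(x_i)$ over all $i<1/h$ before it stops. There
is $A=\poly(s)$ such that, for every $x_0$ and every integer $\kappa\ge1$,
\[
\Pr[S>\kappa A]\le2^{-\kappa}.
\]
\end{prop}

\begin{proof}
Summing Lemma~\ref{l:drift} gives $\EE\,S\le A_0$ for every starting point, where
$A_0=\poly(s)$ is an upper bound for $10\,(2\sup|U|+1)$. We now use the argument
of Khasminskii \cite{Kha59}. Cut the walk into blocks, closing a block as soon as
its cost exceeds $2A_0$. By the Markov property and Markov's inequality, each
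block is closed with conditional probability at most~$1/2$. A block costs at most
$A=2A_0+1$. So $S>\kappa A$ requires $\kappa$ closed blocks.
\end{proof}

\section{Main construction and proof}\label{s:main}

Let $\delta\le q$ be a moderate power of two, to be fixed in
Lemma~\ref{l:bridge}.

\subsection{One long step}
We cannot compute $\rho$, but the following test is enough.

\begin{lemma}\label{l:step}
There are a moderate $\beta$, at least the bound in
Proposition~\ref{p:cover}\textup{(iv)}, and a polynomial time procedure as follows.
The input is a rational $r\ge\delta$, numbers $t,t'\in\mathbb Q(\ii)$ with
$|t|\le T$ and $|t'-t|\le r$, and a known $x\in\tau^{-1}(t)$ with
$\|D\Phi(x)^{-1}\|\le\beta$.
\begin{enumerate}
\item If $\rho(x)\ge4r$, the procedure accepts.
\item If it accepts, then $\phi_x$ extends to the closed disc of radius~$r$, with
$\|D\Phi^{-1}\|\le\beta$ along it, and the procedure computes $\phi_x(t')$.
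\end{enumerate}
\end{lemma}

\begin{proof}
Reject if $r>1/4$. Write $\phi_x(t+\zeta)=\sum_l a_l\zeta^l$, and let
$K=\poly(s)$ be chosen below. We can compute $a_0,\ldots,a_K$ to polynomially many
digits. Indeed, for a dyadic $\tilde x$ near~$x$, solve
$\Phi(y(\zeta))=\Phi(\tilde x)+(0,\zeta)$, $y(0)=\tilde x$, exactly and term by term.
Each term requires one linear system with matrix $D\Phi(\tilde x)$. The $l$-th
coefficient, $l\ge1$, has denominator $J(\tilde x)^{2l-1}$ up to a power of two of
polynomial length, so all numbers have polynomial length. By Lemma~\ref{l:ift} and
Cauchy's estimates, these coefficients are within
$2^{\poly(s)}\|\tilde x-x\|$ of the~$a_l$.

Compute $\max_{l\le K}\|a_l\|(4r)^l$ to within $R/2$, and accept if the result is at
most $3R/2$. Cauchy's estimates and Proposition~\ref{p:cover}(i) give~(i).

Suppose that we accept. Then $p(\zeta)=\sum_{l\le K}a_l\zeta^l$ satisfies
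$\|p\|\le4R$ for $|\zeta|\le2r$. On this disc the residual
\[
E(\zeta)=\Phi(p(\zeta))-(0,t+\zeta)
\]
has a moderate bound $M$ independent of~$K$, and it vanishes to order $K+1$ at
zero. By the estimates of Schwarz and Cauchy, for $|\zeta|\le r$ we have
\[
\|p'\|\le4R/\delta,\qquad \|E\|,\ \|E'\|\le(2M/\delta)(3/4)^K.
\]
For large $K$, Proposition~\ref{p:cover}(ii) applies at $p(\zeta)$. Since
$D\Phi(p)\,p'=(0,1)+E'$, Lemma~\ref{l:row} gives $\|D\Phi(p)^{-1}\|\le\beta/2$. Here
$\beta$ is moderate, and depends neither on $K$ nor on the bound assumed at~$x$.

Now take $K$ large compared with $\log\beta$. By Lemma~\ref{l:ift}, the equation
$\Phi(y)=(0,t+\zeta)$ has a solution within $\beta\|E(\zeta)\|$ of $p(\zeta)$. It is
unique in a much larger ball, and $\|D\Phi^{-1}\|\le\beta$ there. So it is
continuous in $\zeta$ and equals $x$ at $\zeta=0$. It is the required extension
of~$\phi_x$, and Newton's method computes it from $p(\zeta)$.
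\end{proof}

\subsection{The construction}\label{ss:constr}
A dyadic subinterval $I$ of $[0,1]$ has \emph{level} $j$ if $|I|=2^{-j}$. Suppose
that each $I$ of level less than $L$ carries a \emph{displacement} $v_I\in\cc$.
Define a path $\gamma$ by $\gamma(0)=0$, $\gamma(1)=1$ and
\[
\gamma\Bigl(\frac{t+t'}2\Bigr)=\frac{\gamma(t)+\gamma(t')}2+v_I
\qquad\text{for } I=[t,t'],
\]
and make it linear on the intervals of level~$L$. Call the displacements
\emph{admissible} if $|v_I|\le\frac L2\sqrt{|I|}$ for all~$I$.

For admissible displacements, induction shows that the increment of $\gamma$ over
an interval $I$ of level $j\le L$ has modulus at most $3L\sqrt{|I|}$. On~$I$, the
path stays within $2L\sqrt{|I|}$ of its chord. In particular $|\gamma|\le1+2L\le T$.
For $I$ of level~$j$, put
\[
r_I=\begin{cases}
8L\cdot2^{-\lfloor j/2\rfloor}&\text{if } j\le L,\\[2pt]
\max\bigl(\delta,\ |\mathrm{Re}\,\zeta_I|+|\mathrm{Im}\,\zeta_I|\bigr)&\text{if } j>L,
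\end{cases}
\]
where $\zeta_I$ is the increment of $\gamma$ over~$I$. Then $\gamma(I)$ has diameter
at most~$r_I$.

We define the \emph{traversal} of an interval $I$ from a point $x$ lying over the
initial point of $\gamma|_I$:
\begin{itemize}
\item If $\rho(x)\ge4r_I$, move to the point of $\phi_x$ over the final point of
$\gamma|_I$.
\item Otherwise \emph{split} $I$: read $v_I$ if its level is less than~$L$, and
traverse the two halves of $I$ in order.
\end{itemize}
The traversal of $[0,1]$ starts in $\tau^{-1}(0)$. The backward traversal is
defined symmetrically and starts in $\tau^{-1}(1)$. If a traversal terminates, it
describes a lift of $\gamma$ that avoids the ramification points. Each of its
decisions depends only on the starting point and the displacements read so far.
It is thus a decision tree in the~$v_I$.

The \emph{lifting algorithm} is the same recursion, with the test
$\rho(x)\ge4r_I$ replaced by Lemma~\ref{l:step}. It follows the same lift, and it
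splits only intervals that the traversal splits. We therefore need to bound the
number of splits.

\subsection{Gaussian displacements}
Let $\gamma^*$ be the path with displacements $v_I^*=\frac12\sqrt{|I|}\,\Gamma_I$,
for independent standard Gaussians~$\Gamma_I$. This is L\'evy's construction. The
vertices $\gamma^*(ih)$ are distributed as a walk from $0$ with independent steps
$\sqrt h\,\Gamma$, conditioned to be at $1$ after $1/h$ steps.

\begin{lemma}\label{l:bridge}
For a suitable moderate~$\delta$, the following hold with probability at least
$1-2^{-s^2}$.
\begin{enumerate}
\item All $|\Gamma_I|\le L-1$.
\item The distance from $\gamma^*$ to every critical value is at least $6\delta$.
\item Every lift $x^*$ of $\gamma^*$ satisfies
$\sum_{i=0}^{1/h}c(x^*(ih))\le4s^2A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) fails with probability at most $2^Le^{-(L-1)^2}$. When it holds,
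$|\gamma^*|\le T$.

The law of the first half of $\gamma^*$ has density
$2\exp\bigl(1-2|1-\gamma^*(\frac12)|^2\bigr)<6$ with respect to that of the
unconditioned Gaussian walk from~$0$. The same bound holds for the second half,
run backward from~$1$. Every lift of $\gamma^*$ consists of a lift of the first
half from $\tau^{-1}(0)$ and a lift of the reversed second half from
$\tau^{-1}(1)$. At the price of a factor $12$ in probability, it suffices to treat
one unconditioned half.

Some step is longer than $q$ with probability at most $2^Le^{-L^2}$. Otherwise,
the first segment is far from the critical values, by
Proposition~\ref{p:cover}(iv) and \eqref{eq:L}. The initial point of any later
segment has density at most $1/(\pi h)$ and is independent of its increment. A
segment of length at most $q$ thus comes within $6\delta$ of a given point with
probability $O(\delta/h)$. This contributes $O(N\delta/h^2)$ in total.

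Conditioned on having no long step, each lift is the walk of
Proposition~\ref{p:tail}. The fiber has at most $d\cD\le s^{s+1}$ points. So the
probability that the half stays in $|\tau|\le T$ and some lift of it costs more
than $2s^2A$ is at most $s^{s+1}2^{-2s^2}$. As $L\ge s^2$, the sum of all these
bounds is less than $2^{-s^2}$ for a small enough moderate~$\delta$.
\end{proof}

\begin{lemma}\label{l:splits}
There is $Q=\poly(s)$ with the following property. Suppose that $\gamma^*$
satisfies Lemma~\ref{l:bridge}, and that $\gamma$ has admissible displacements with
$|v_I-v_I^*|\le\delta/L$. Then every traversal of~$\gamma$, forward or backward,
makes fewer than $Q$ splits.
\end{lemma}

\begin{proof}
We have $|\gamma-\gamma^*|\le\delta$. So the lifts of $\gamma$ are the paths
$x(t)=\phi_{x^*(t)}(\gamma(t))$, for lifts $x^*$ of~$\gamma^*$. By \eqref{eq:lip},
\begin{equation}\label{eq:compare}
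\rho(x(t))\ge\rho(x^*(t))-\delta\ge5\delta.
\end{equation}

Let $I$ be a split interval of level $j\le L$. Then $\rho(x(t))<5r_I$ for all
$t\in I$. Indeed, otherwise $\phi_{x(t)}$ would contain the whole lift over~$I$, and
\eqref{eq:lip} would give $\rho\ge4r_I$ at both ends. As $\delta\le q\le r_I$, we get
$\max(\rho(x^*(t)),q)\le6r_I$ on~$I$. The times $ih\in I$, without the right
endpoint, therefore contribute at least
\[
\frac{|I|}{36\,r_I^2}\ \ge\ \frac1{5000L^2}
\]
to the sum in Lemma~\ref{l:bridge}(iii). So there are $O(L^2s^2A)$ splits at each
level $j\le L$.

Now let $I$ be a split interval of level~$L$. We have $4r_I\le48q\le r_1$. By
Lemma~\ref{l:theta}, there is a single point $b$ with $\rho(x(t))=|\gamma(t)-b|$ for
all $t\in I$. Let $I'\subsetneq I$ be split. By \eqref{eq:compare} we have
$r_{I'}>\delta$, and so $r_{I'}\le\sqrt2\,|\zeta_{I'}|$. Thus the segment
$\gamma(I')$ starts within $6|\zeta_{I'}|$ of~$b$. The segments of a given level
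inside $\gamma(I)$ are collinear and have equal lengths, so at most $13$ of them
are split. Since $r_{I'}>\delta$, at most $\log_2(1/\delta)$ further levels contain
a split. The total number of splits is $O\bigl(L^2s^2A\,(L+\log(1/\delta))\bigr)$.
\end{proof}

\subsection{Proof of Lemma~\ref{l:main}}\label{ss:proof}
We first make the displacements discrete. A standard Gaussian can be written as
$\Gamma=\sqrt{-\log y}\;e^{2\pi\ii y'}$, with $y,y'$ independent and uniform on
$(0,1)$. If $|\Gamma|\le L-1$, then $y\ge e^{-L^2}$. So for a large enough
$m=\poly(s)$, the first $m/2$ binary digits of $y$ and of $y'$ determine $\Gamma$ to
the accuracy that we need. We obtain a polynomial time rule which takes $I$ and a
string $\omega_I\in\{0,1\}^m$, and returns a dyadic number $v_I$ such that:
\begin{itemize}
\item $|v_I|\le\frac L2\sqrt{|I|}$ always (return $0$ if the approximation is
undefined or violates this bound);
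\item $|v_I-v_I^*|\le\delta/L$ if $\omega_I$ consists of the digits belonging to
$\Gamma_I$, and $|\Gamma_I|\le L-1$.
\end{itemize}
Fix a starting point in $\tau^{-1}(0)\cup\tau^{-1}(1)$. If the $\omega_I$ are
independent and uniform, then by Lemmas~\ref{l:bridge} and~\ref{l:splits} the
traversal from this point reaches $Q$ splits with probability at most $2^{-s^2}$.

We now shorten the description of the path. Take $m\ge L$ of the form
$2\cdot3^l$, so that $X^m+X^{m/2}+1$ is irreducible over $\mathbb F_2$ and defines
$\mathbb F_{2^m}$. Label the intervals of level less than $L$ by distinct elements
of this field. The random string of the lemma is a uniformly random polynomial
over $\mathbb F_{2^m}$ of degree less than~$Q$, and $\omega_I$ is its value at the
label of~$I$. The string has length $mQ=\poly(s)$, and any $Q$ of the $\omega_I$ are
independent and uniform.

The traversal from a fixed point, cut off at its $Q$-th split, is a decision tree
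that reads at most $Q$ of the~$\omega_I$. Each leaf therefore has the same
probability as under full independence. So this traversal reaches $Q$ splits with
probability at most $2^{-s^2}$. There are at most $2s^{s+1}$ starting points. With
probability at least $1-2^{-2s}$, all their traversals terminate with fewer than
$Q$ splits.

In that event all the required lifts exist and avoid the ramification points. The
lifting algorithm follows each of them with at most $2Q$ calls to
Lemma~\ref{l:step}. Every interval that it visits has level at most~$Q$, so the
inputs to these calls have polynomial length. This completes the proof. \qed

\section{Final Remarks}\label{s:final}

\subsection{Sampling and parallel computation}
Once a good key is fixed, a uniform index $a$ gives an exactly uniform zero
$z(a)$, and distinct indices give distinct zeros. Any $k\le\cD$ zeros can thus be
found in time $k\cdot\poly(s,p)$, without storing or comparing them. With $\cD$
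processors that share only the key, all zeros are found in time $\poly(s,p)$.

\subsection{The role of the tail bound}
A polynomial bound on the expected cost of one solution path would not suffice
for Theorem~\ref{t:main}. A path that turns out to be expensive cannot be restarted
with a fresh homotopy, since it may then arrive at a zero that already has another
number. Proposition~\ref{p:tail} allows a union bound over all paths. Its
exponential decay comes from the boundedness of $U$ at the ramification points,
which is why we need them to be simple.

\subsection{Other enumerative problems}
Apart from size bounds, Sections~\ref{s:walk} and~\ref{s:main} use only
Proposition~\ref{p:cover}. For Schubert problems or for sparse systems, an
analogue would be an efficient bijection between the solutions and the
combinatorial objects that count them. The main hypothesis to be checked is the
bound on solutions in Proposition~\ref{p:cover}(i). We do not know how to arrange
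it in those settings.

\subsection{Derandomization}
Randomness is used only to produce the key. We do not know how to find a good key
deterministically, or how to verify in polynomial time that a given key is good
for all $\cD$ indices.

\end{document}
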